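\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{properties}[lem]{Properties}
\newtheorem{para}[lem]{}

\newcommand{\m}{\mathfrak m}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\nn}{\mathbb N}
\newcommand{\zz}{\mathbb Z}
\newcommand{\HH}{\mathrm H}
\newcommand{\bX}{\mathbf X}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cx}{\operatorname{cx}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\length}{\operatorname{length}}

\begin{document}

\title[Bounded Betti sequences are eventually periodic]
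{Bounded Betti sequences over local rings\\ are eventually periodic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Betti numbers, complexity, Poincar\'e series, complete intersection
dimension, DG module, rank function}
\subjclass[2020]{13D02, 13D05, 13D40, 16E45}

\begin{abstract}
We prove that every bounded sequence of Betti numbers over a commutative
Noetherian local ring is eventually periodic. More precisely, the Betti numbers
of a complex with finite homology either are eventually periodic or grow at
least linearly, and the same is true of its Bass numbers. Thus the rationality
of Poincar\'e series, known for complexes of finite complete intersection
dimension, holds for all complexes of complexity one.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Finiteness of complete intersection dimension imposes a rigid pattern on Betti
numbers. Avramov, Gasharov, and Peeva~\cite{AGP} showed that it makes the
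Poincar\'e series of a module rational, with a pole at $t=1$ whose order is the
complexity, and Sather-Wagstaff~\cite[(3.10)]{SW} carried this over to
complexes. These results rest on the cohomology operators supplied by a
quasi-deformation. Gerko's lower complete intersection dimension~\cite{Gerko}
comes with no such operators: by~\cite[(5.13)]{SW}, over a local ring it is
finite precisely when the G-dimension and the complexity are finite. One is
led to ask how much of the pattern is forced by slow growth alone.

The first case is that of bounded Betti numbers, and the question goes back to
1980. Eisenbud~\cite{Eis} proved that over a complete intersection a minimal
resolution with bounded ranks is eventually periodic of period two, and he
conjectured the same for all local rings. Ramras~\cite{Ram} asked whether every
Betti sequence either is eventually constant or tends to infinity; see
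also~\cite{Asym}, \cite[\S4.3]{IFR}, and~\cite{MP}. Gasharov and
Peeva~\cite{GP} disproved Eisenbud's conjecture by exhibiting resolutions of
constant rank that are not eventually periodic. The earlier positive results on
bounded Betti sequences, such as those in~\cite{Asym,AGP,Eis,GP,Lescot},
restrict the ring or the module. Over arbitrary local rings,
Kimura~\cite{Kim} recently bounded the ratios of consecutive Betti numbers.

Our main result needs no hypothesis on the ring or on the complex.

\begin{mainthm}
Let $R$ be a commutative Noetherian local ring and $X$ a homologically finite
complex of $R$-modules. Exactly one of the following holds.
\begin{enumerate}[\rm(i)]
\item There is an integer $q\geq1$ with $\beta^R_{n+q}(X)=\beta^R_n(X)$ for all
$n\gg0$.
\item There is a real number $\varepsilon>0$ with
$\beta^R_n(X)\geq\varepsilon n$ for all $n\gg0$.
\end{enumerate}
In particular, every bounded Betti sequence is eventually periodic.
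\end{mainthm}

So Ramras's dichotomy holds with ``periodic'' in place of ``constant'', and
although the differentials in a resolution of bounded rank need not repeat, the
ranks must. The linear bound is attained by the residue field of a complete
intersection of codimension two. We do not determine which periods occur, and
we do not settle rationality in complexity greater than one.

The proof has two parts. A semicontinuity argument shows that a bounded Betti
sequence eventually lies above a periodic sequence and agrees with it on
arbitrarily long intervals. This is in the spirit of the work of Bell, Ghioca,
and Tucker~\cite{BGT} on orbits in Noetherian spaces. It cannot suffice, since
over noncommutative finite-dimensional algebras there can be infinitely many
exceptional terms; see Example~\ref{ex:nc}. The exceptions are removed by the
estimate
\[ \Bigl|\sum_{i\geq0}\beta^R_{n+i}(X)t^i-\frac{\gamma}{1-t}\Bigr|\leq C
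\qquad(t_0\leq t<1), \]
in which $\gamma$, $C$, and $t_0$ are independent of $n$. To obtain it, we write
the Poincar\'e series as a quotient of two values of a rank function defined
through tensor products; this is where commutativity enters. Rank functions on
derived categories are studied by Chuang and Lazarev~\cite{CL}, and the way ours
depends on $t$ resembles the weighted $L^2$-Betti numbers of~\cite{DDJO}. No
result of these two papers is used.

Section~\ref{sec:back} moves the problem to a finite-dimensional DG algebra. The
rank function is constructed in Section~\ref{sec:rank}, and its behavior at
$t=1$ is determined in Section~\ref{sec:order}. Bounded sequences are treated in
Section~\ref{sec:bounded}, which also covers doubly infinite resolutions.
Section~\ref{sec:main} completes the proof of the theorem and records its
consequences.

\section{Background}\label{sec:back}

Here we fix notation and make two preliminary reductions. We refer
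to~\cite{IFR} for DG algebras and semifree DG modules.

\textbf{In what follows, $(R,\m,k)$ is a commutative Noetherian local ring.}

\begin{para}
A complex of free $R$-modules $L$ is \emph{minimal} if
$\partial(L)\subseteq\m L$. A complex $X$ is \emph{homologically finite} if
$\HH(X)$ is a finitely generated $R$-module. It then has a minimal free
resolution $L$, and one sets $\beta_n^R(X)=\rank_R L_n$ and
$P^R_X(t)=\sum_n\beta^R_n(X)t^n$. The \emph{complexity} $\cx_R(X)$ is the
infimum of the integers $d\geq0$ with $\beta_n^R(X)=O(n^{d-1})$. For $n\gg0$,
the module $\operatorname{Coker}(\partial^L_{n+1})$ has Betti numbers
$\beta^R_n(X),\beta^R_{n+1}(X),\dots$, so eventual properties of Betti sequences
can be checked on modules.
\end{para}

The next fact is due to Kimura~\cite[(2.2)]{Kim}. We include a short proof.

\begin{lem}\label{lem:ratio}
There is a constant $C$ such that every finite $R$-module $N$ satisfies
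$\beta^R_n(N)\leq C\beta^R_{n-1}(N)$ for $n\gg0$.
\end{lem}

\begin{proof}
Let $K$ be the Koszul complex on minimal generators of $\m$. For $h\gg0$ the
subcomplex $J$ with $J_i=\m^{h-i}K_i$ is exact, by a result of
Serre~\cite[(4.1.6)]{IFR}. Let $L$ be the minimal resolution of $N$. The
surjection $R/\m^h\to k$ factors through the complex $K/J$, and
$\HH(L\otimes_RK/J)\cong\HH(N\otimes_RK)$ is bounded. For $n\gg0$, therefore,
the $n$-cycles of $L/\m^hL$ lie in $\m L_n/\m^hL_n$. Hence $L_n/\m L_n$ is a
subquotient of $L_{n-1}/\m^hL_{n-1}$, and one can take $C=\length(R/\m^h)$.
\end{proof}

\begin{para}\label{para:A}
Let $c\geq0$ be an integer and $A$ a finite-dimensional graded-commutative DG
$k$-algebra concentrated in degrees $0,\dots,c$, with $A_0=k$ and
$\partial(A_1)=0$. The DG ideal $\aaa=A_{\geq1}$ satisfies $\aaa^{c+1}=0$.

All DG $A$-modules are assumed finite-dimensional in each degree, and $\otimes$
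means $\otimes_A$. For a DG module $X$, put
\[ |X|=\dim_kX\qquad\text{and}\qquad h_X(t)=\sum_i\dim_k\HH_i(X)\,t^i. \]
We call $X$ \emph{short} if it is concentrated in degrees $0,\dots,c$. The soft
truncation $\tau_{\leq n}X=X/(X_{>n}+\partial X_{n+1})$ is a DG quotient of $X$,
and $\tau_{\geq n}X=X_{>n}\oplus\ker(\partial_n)$ is a DG submodule.
\end{para}

\begin{para}\label{para:min}
A DG module $F$ is \emph{minimal} if its underlying graded module is
$A\otimes_kV$ with $V$ bounded below, and $\partial(F)\subseteq\aaa F$. Set
$P_F(t)=\sum_n\dim_k(V_n)t^n$, and call $F$ \emph{finite} if $V$ is
finite-dimensional. The DG submodule $F^{\leq n}=A\otimes_kV_{\leq n}$ and the
quotient $F^{\geq n}=F/F^{\leq n-1}$ are minimal. If $F$ and $G$ are minimal,
then so is $F\otimes G$, and $P_{F\otimes G}=P_FP_G$.

The functor $-\otimes F$ preserves quasiisomorphisms. For $X$ bounded below, the
filtration by the submodules $X\otimes F^{\leq n}$ gives a coefficientwise
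inequality
\begin{equation}\label{eq:filt}
h_{X\otimes F}(t)\preccurlyeq h_X(t)P_F(t).
\end{equation}
Every bounded below DG module $X$ has a minimal resolution
$F\xrightarrow{\simeq}X$, obtained by adjoining, one degree at a time, a basis
for the homology of the mapping cone. Let $E$ denote a minimal resolution of
$k$. By the bar construction, $E\otimes k$ is a subquotient of the tensor
algebra on $\Sigma\aaa$, so $P_E(t)$ converges for small $t>0$.
\end{para}

The following standard construction applies in mixed characteristic as well.

\begin{prop}\label{prop:transfer}
There is a DG algebra $A$ as in~\ref{para:A}, depending only on $R$, with the
following property. For each finite $R$-module $N$ there are a minimal DG
$A$-module $F$, a short DG $A$-module $M$, and a quasiisomorphism $F\to M$ such
that
\[ P_F(t)=P^R_N(t)\qquad\text{and}\qquad
|M|\leq|A|\bigl(\beta^R_0(N)+\dots+\beta^R_c(N)\bigr). \]
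\end{prop}

\begin{proof}
Completion preserves Betti numbers, so assume that $R$ is a quotient of a
regular local ring $Q$, and set $c=\dim Q$. Choose a graded-commutative DG
$Q$-algebra resolution $B\xrightarrow{\simeq}R$ with $B_0=Q$ and each $B_i$
finite free over $Q$; see~\cite[\S2.1]{IFR}. The homology $\Tor^Q(R,k)$ of
$B\otimes_Qk$ vanishes above degree $c$. Thus $A=\tau_{\leq c}(B\otimes_Qk)$ is
as in~\ref{para:A}, and $B\otimes_Qk\to A$ is a quasiisomorphism of DG algebras.

Let $U$ be a semifree resolution of $N$ over $B$ with finitely many basis
elements in each degree and none in negative degrees. Then $U\otimes_BR$ is an
$R$-free resolution of $N$, and $U$ is a $Q$-free resolution, so
\[ \HH(U\otimes_Bk)\cong\Tor^R(N,k)\quad\text{and}\quad
\HH(U\otimes_BA)\cong\HH(U\otimes_Qk)\cong\Tor^Q(N,k). \]
Let $F$ be a minimal resolution of the semifree DG module $U\otimes_BA$. The
first isomorphism gives $P_F=P^R_N$. The others show that $\HH_i(F)=0$ for
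$i>c$, so $M=\tau_{\leq c}F$ has the required properties.
\end{proof}

\section{A Rank Function for DG Modules}\label{sec:rank}

In this section and the next, $A$ is any DG algebra as in~\ref{para:A}. We
measure a DG module by the homology that cannot be removed by tensoring with a
finite minimal DG module.

\begin{defn}
Let $0<t\leq1$, and let $X$ be a bounded below DG module with $h_X(t)<\infty$.
Set
\[ \nu_X(t)=\inf\Bigl\{\frac{h_{X\otimes G}(t)}{P_G(t)}\Bigm|
\text{$G$ is a nonzero finite minimal DG module}\Bigr\}. \]
\end{defn}

\begin{properties}\label{props}
Let $X$ and $Y$ be as in the definition.
\begin{enumerate}[(1)]
\item One has $0\leq\nu_X(t)\leq h_X(t)$, as is seen by taking $G=A$.
\item If $Z$ is the cone of a morphism $X\to Y$, then
$|\nu_X(t)-\nu_Y(t)|\leq t^{-1}h_Z(t)$. Indeed, the long exact sequence
and~\eqref{eq:filt} give
\[ |h_{X\otimes G}(t)-h_{Y\otimes G}(t)|\leq t^{-1}h_{Z\otimes G}(t)
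\leq t^{-1}h_Z(t)P_G(t). \]
In particular, $\nu$ is invariant under quasiisomorphisms.
\item For small $t>0$ one has $\nu_A(t)\geq1/P_E(t)>0$, because
$P_G=h_{G\otimes k}=h_{G\otimes E}\preccurlyeq h_GP_E$.
\end{enumerate}
\end{properties}

Passing to the infimum turns~\eqref{eq:filt} into an equality.

\begin{lem}\label{lem:mult}
Let $0<t\leq1$. If $X$ is bounded below with $h_X(t)<\infty$ and $F$ is minimal
with $P_F(t)<\infty$, then $\nu_{X\otimes F}(t)=\nu_X(t)P_F(t)$.
\end{lem}

\begin{proof}
Assume first that $F$ is finite and nonzero. For each nonzero finite minimal
$G$, one has
\[ \nu_X(t)P_F(t)P_G(t)\leq h_{X\otimes F\otimes G}(t)
\leq h_{X\otimes G}(t)P_F(t). \]
The first inequality is the definition of $\nu_X(t)$, applied to $F\otimes G$.
The second follows from~\eqref{eq:filt} and $F\otimes G\cong G\otimes F$. Divide
by $P_G(t)$ and take the infimum.

In general, the cone of $X\otimes F^{\leq n-1}\to X\otimes F$ is quasiisomorphic
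to $X\otimes F^{\geq n}$, and
$h_{X\otimes F^{\geq n}}(t)\leq h_X(t)P_{F^{\geq n}}(t)$ tends to $0$ as
$n\to\infty$. Now apply~\ref{props}(2) and the finite case.
\end{proof}

Averaging over the truncations of $G$ lets us compare different values of $t$.

\begin{lem}\label{lem:lip}
For a short DG module $X$ and $0<t<1$, one has
\[ |\nu_X(t)-\nu_X(1)|\leq(c+1)|X|(1-t). \]
\end{lem}

\begin{proof}
Fix a nonzero finite minimal DG module $G=A\otimes_kV$, and put
$r_j=\dim_kV_j$ and $\eta_i=\dim_k\HH_i(X\otimes G)$.

The map $X\otimes G^{\leq n}\to X\otimes G$ is bijective in degrees at most $n$,
so it induces an isomorphism on $\HH_i$ for $i<n$. In degrees at least $n$, its
source lies in $X\otimes_k(V_{n-c}\oplus\dots\oplus V_n)$. By
Lemma~\ref{lem:mult} and~\ref{props}(1),
\[ \nu_X(1)\sum_{j\leq n}r_j\leq h_{X\otimes G^{\leq n}}(1)
\leq\sum_{i\leq n}\eta_i+|X|\sum_{j=n-c}^nr_j. \]
Multiply by $(1-t)t^n$ and sum over $n\in\zz$ to obtain
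\[ \nu_X(1)P_G(t)\leq h_{X\otimes G}(t)+(c+1)|X|(1-t)P_G(t). \]

Similarly, $X\otimes G\to X\otimes G^{\geq n}$ induces an isomorphism on $\HH_i$
for $i>n+c$. In degrees at most $n+c$, its target lies in
$X\otimes_k(V_n\oplus\dots\oplus V_{n+c})$. Hence
\[ \nu_X(t)\sum_{j\geq n}r_jt^j\leq\sum_{i\geq n}\eta_it^i
+|X|\sum_{j=n}^{n+c}r_jt^j. \]
Multiply by $(1-t)t^{-n}$ and sum over $n\in\zz$ to obtain
\[ \nu_X(t)P_G(1)\leq h_{X\otimes G}(1)+(c+1)|X|(1-t)P_G(1). \]
Divide the two resulting inequalities by $P_G(t)$ and $P_G(1)$, respectively,
and take infima over $G$.
\end{proof}

\section{The Order of Vanishing}\label{sec:order}

By Lemma~\ref{lem:mult}, a Poincar\'e series that converges on $(0,1)$ is a
quotient $\nu_M/\nu_A$ there. Both functions may vanish at $t=1$, so we need to
divide them by $1-t$ without losing the estimate of Lemma~\ref{lem:lip}. As the
infimum defining $\nu$ need not be attained, we work with sequences of DG
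modules.

\begin{defn}
Fix a nonprincipal ultrafilter on the positive integers, and write $\lim_j$ for
limits along it. A \emph{family} $\bX=(X_j,a_j)_{j\geq1}$ consists of short DG
modules $X_j$ and real numbers $a_j>0$ such that $|X_j|/a_j$ is bounded. Set
\[ |\bX|=\lim_j|X_j|/a_j\qquad\text{and}\qquad
\nu_{\bX}(t)=\lim_j\nu_{X_j}(t)/a_j\quad(0<t\leq1). \]
For $\ell\geq0$, the family is \emph{$\ell$-nilpotent} if there are morphisms of
short DG modules $f_j\colon X_j\to Y_j$ with
\[ \aaa^{\ell}f_j(X_j)=0\qquad\text{and}\qquad
\lim_jh_{\Cone(f_j)}(1)/a_j=0. \]
\end{defn}

\begin{para}\label{para:fam}
Every family is $(c+1)$-nilpotent, by way of the identity maps. If $\bX$ is
$0$-nilpotent, then each $f_j$ is zero, so
$\nu_{X_j}(t)\leq h_{X_j}(1)\leq h_{\Cone(f_j)}(1)$ and $\nu_{\bX}$ vanishes
identically. For any family, Lemma~\ref{lem:lip} yields
\[ |\nu_{\bX}(t)-\nu_{\bX}(1)|\leq(c+1)|\bX|(1-t). \]
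\end{para}

The next lemma is the key step.

\begin{lem}\label{lem:divide}
Let $\ell\geq1$, and let $\bX$ be an $\ell$-nilpotent family with
$\nu_{\bX}(1)=0$. There is an $(\ell-1)$-nilpotent family $\bX'$ such that
\[ |\bX'|\leq(c+1)|\bX|\qquad\text{and}\qquad
\nu_{\bX'}(t)=\frac{\nu_{\bX}(t)}{1-t}\quad\text{for $0<t<1$}. \]
\end{lem}

\begin{proof}
We first treat a single morphism $f\colon X\to Y$ of short DG modules with
$\aaa^{\ell}f(X)=0$. Let $G$ be a nonzero finite minimal DG module, and put
\[ r=P_G(1),\qquad u=h_{X\otimes G}(1),\qquad v=h_{\Cone(f)}(1). \]
The DG module $\widetilde G=\bigoplus_{s\in\zz}\Sigma^sG$ has $r$ basis elements
in every degree, and $\HH_i(X\otimes\widetilde G)$ has dimension $u$ for every
$i$. Let $G^-$ be the DG submodule generated by the basis elements of negative
degree, and consider the sequence
\begin{equation}\label{eq:split}
0\to G^-\to\widetilde G\to G^+\to0,
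\end{equation}
which is split as a sequence of graded $A$-modules. The quotient $G^+$ is
minimal, with $P_{G^+}(t)=r/(1-t)$. The off-diagonal component of the
differential of $\widetilde G$ is a morphism $\delta\colon G^+\to\Sigma G^-$,
and its image lies in $\aaa\Sigma G^-$ because $G$ is minimal. Thus the image of
\[ \varphi=f\otimes\delta\colon X\otimes G^+\to Y\otimes\Sigma G^- \]
is annihilated by $\aaa^{\ell-1}$. The source of $\varphi$ is concentrated in
degrees at least $0$, and its target in degrees at most $c$. So $\varphi$
induces a morphism of short DG modules
\[ f'\colon X'=\tau_{\leq c}(X\otimes G^+)\longrightarrow
Y'=\tau_{\geq0}(Y\otimes\Sigma G^-) \]
with $\aaa^{\ell-1}f'(X')=0$. We claim that
\begin{gather}
|X'|\leq(c+1)r|X|,\label{eq:size}\\
\Bigl|\nu_{X'}(t)-\frac{r\,\nu_X(t)}{1-t}\Bigr|\leq\frac{u}{1-t}
\quad\text{for $0<t<1$},\label{eq:nu}\\
h_{\Cone(f')}(1)\leq2(c+1)(u+rv).\label{eq:cone}
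\end{gather}

Only the basis elements of $G^+$ in degrees $0,\dots,c$ contribute to $X'$,
which proves~\eqref{eq:size}.

The DG module $X\otimes G^-$ vanishes in degrees at least $c$.
By~\eqref{eq:split}, it follows that $\HH_i(X\otimes G^+)$ has dimension $u$ for
$i>c$. The cone $Z$ of $X\otimes G^+\to X'$ therefore has
$h_Z(t)=ut^{c+2}/(1-t)$. Now~\eqref{eq:nu} follows from~\ref{props}(2) and
Lemma~\ref{lem:mult}.

For~\eqref{eq:cone}, factor $\varphi$ as $X\otimes\delta$ followed by
$f\otimes\Sigma G^-$. Up to sign, $\HH_i(X\otimes\delta)$ is the connecting map
of the sequence obtained by tensoring~\eqref{eq:split} with $X$, so its kernel
and cokernel have dimension at most $u$. The DG module $\Sigma G^-$ is a direct
sum of finite minimal DG modules and has at most $r$ basis elements in each
degree. By~\eqref{eq:filt}, each homology space of $\Cone(f)\otimes\Sigma G^-$
has dimension at most $rv$. Hence the kernel and cokernel of $\HH_i(\varphi)$
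have dimension at most $u+rv$. For $0\leq i\leq c$ the map $\HH_i(f')$ is
identified with $\HH_i(\varphi)$, and for other $i$ its source and target are
zero. This proves the claim.

Now let $f_j\colon X_j\to Y_j$ show that $\bX$ is $\ell$-nilpotent. Choose $G_j$
so that, in the notation above, $u_j/r_j\leq\nu_{X_j}(1)+a_j/j$. Then
\[ \lim_j\frac{u_j}{a_jr_j}=0\qquad\text{and}\qquad\lim_j\frac{v_j}{a_j}=0. \]
Set $\bX'=(X'_j,a_jr_j)$. Dividing~\eqref{eq:size}--\eqref{eq:cone} by $a_jr_j$
and passing to the limit gives all the assertions.
\end{proof}

\begin{prop}\label{prop:order}
Let $X$ be a short DG module such that $\nu_X$ is not identically zero on
$(0,1)$. There are an integer $e(X)$ with $0\leq e(X)\leq c$ and a real number
$\gamma_X$ with $0<\gamma_X\leq(c+1)^c|X|$ such that
\[ \Bigl|\frac{\nu_X(t)}{(1-t)^{e(X)}}-\gamma_X\Bigr|\leq(c+1)^{c+1}|X|(1-t)
\qquad\text{for $0<t<1$}. \]
\end{prop}

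\begin{proof}
Start with the constant family $(X,1)$, which is $(c+1)$-nilpotent, and apply
Lemma~\ref{lem:divide} for as long as the value of $\nu$ at $1$ is zero. This
cannot be done $c+1$ times, since by~\ref{para:fam} the function
$\nu_X(t)/(1-t)^{c+1}$ would then vanish identically. After $e\leq c$ steps one
reaches a family $\bX$ with
\[ \nu_{\bX}(1)>0,\qquad|\bX|\leq(c+1)^c|X|,\qquad
\nu_{\bX}(t)=\nu_X(t)/(1-t)^e\quad(0<t<1). \]
Take $e(X)=e$ and $\gamma_X=\nu_{\bX}(1)\leq|\bX|$, and apply the inequality
in~\ref{para:fam}.
\end{proof}

For our purposes, the essential feature of the next result is that the error
term depends on $M$ only through its dimension.

\begin{thm}\label{thm:estimate}
There are constants $C>0$ and $t_0\in(0,1)$, depending only on $A$, with the
following properties.
\begin{enumerate}[\rm(i)]
\item One has $\nu_A(t)>0$ for $t_0\leq t<1$.
\item Let $F$ be a nonzero minimal DG module that is quasiisomorphic to a short
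DG module $M$, and assume that $P_F(t)$ converges on $(0,1)$. There are an
integer $d$ and a real number $\gamma>0$ such that
\[ |(1-t)^dP_F(t)-\gamma|\leq C|M|(1-t)\qquad\text{for $t_0\leq t<1$}. \]
\end{enumerate}
\end{thm}

\begin{proof}
When Proposition~\ref{prop:order} applies to $X$, write
$g_X(t)=\nu_X(t)/(1-t)^{e(X)}$. It applies to $A$ by~\ref{props}(3). Choose
$t_0$ so that $g_A(t)\geq\gamma_A/2$ for $t_0\leq t<1$; this gives (i).

In (ii), Lemma~\ref{lem:mult} yields $\nu_M=\nu_F=\nu_AP_F$ on $(0,1)$, so the
proposition also applies to $M$. With $d=e(A)-e(M)$ and
$\gamma=\gamma_M/\gamma_A$, one has
\[ (1-t)^dP_F(t)-\gamma=\frac{g_M(t)}{g_A(t)}-\frac{\gamma_M}{\gamma_A}
=\frac{\gamma_A(g_M(t)-\gamma_M)-\gamma_M(g_A(t)-\gamma_A)}{\gamma_Ag_A(t)}. \]
The denominator is at least $\gamma_A^2/2$. By the proposition, the numerator
has absolute value at most $2(c+1)^{2c+1}|A||M|(1-t)$.
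\end{proof}

\section{Bounded Betti Numbers}\label{sec:bounded}

We return to the ring $R$ and fix $A$ as in Proposition~\ref{prop:transfer}.
Resolutions and doubly infinite exact complexes can be handled together.

\begin{para}\label{para:setup}
Let $I$ be $\nn=\{0,1,\dots\}$ or $\zz$. Let $L=(L_n)_{n\in I}$ be a minimal
complex of finite free $R$-modules which is a resolution if $I=\nn$ and is exact
if $I=\zz$. For $n\in I$, put
\[ \beta_n=\rank_RL_n,\qquad s_n=\beta_n+\dots+\beta_{n+c},\qquad
P_n(t)=\sum_{i\geq0}\beta_{n+i}t^i. \]
Applied to $\operatorname{Coker}(\partial^L_{n+1})$,
Proposition~\ref{prop:transfer} provides a minimal DG module $F(n)$ and a short
DG module $M(n)\simeq F(n)$ with $P_{F(n)}=P_n$ and $|M(n)|\leq|A|s_n$.

Suppose that $P_0$ converges on $(0,1)$ and is not a polynomial. Then
Theorem~\ref{thm:estimate} applies to every $F(n)$. Since $P_n(t)\to\infty$ as
$t\to1$, the exponent $d$ is positive. The equality $P_n=\beta_n+tP_{n+1}$ then
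shows that $d$ and $\gamma$ do not depend on $n$. Thus
\begin{equation}\label{eq:uniform}
|(1-t)^dP_n(t)-\gamma|\leq C|A|s_n(1-t)
\qquad\text{for all $n\in I$ and $t_0\leq t<1$}.
\end{equation}
\end{para}

Short DG modules of bounded dimension are parametrized by a Noetherian space.

\begin{para}\label{para:space}
Fix an integer $D$. The DG $A$-module structures on a given finite-dimensional
graded vector space form a Zariski closed subset of some $k^m$, with coordinates
the matrix entries of the differential and of the action of a basis of $A$. Let
$\cX_D$ be the disjoint union of these sets over the finitely many dimension
vectors supported in degrees $0,\dots,c$ with sum at most $D$. This is a
Noetherian topological space.

For $x\in\cX_D$, let $M_x$ be the corresponding DG module. For $i\geq0$, set
\[ b_i(x)=\dim_k\HH_i(M_x\otimes E). \]
On each piece of $\cX_D$, the complex $M_x\otimes E$ has a fixed underlying
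graded vector space, and its differentials have entries that are polynomial in
$x$. Hence each function $b_i$ is bounded, and it is upper semicontinuous: the
sets $\{x\mid b_i(x)\leq B\}$ are open.

If $|A|s_n\leq D$, then $M(n)$ is represented by a point $x_n\in\cX_D$. From
$M(n)\otimes E\simeq F(n)\otimes E\simeq F(n)\otimes k$ one gets
\begin{equation}\label{eq:shift}
b_i(x_n)=\beta_{n+i}\qquad\text{for all $i\geq0$}.
\end{equation}
\end{para}

The periodic pattern comes from the generic values of the functions $b_i$.

\begin{lem}\label{lem:minorant}
In the setting of~\ref{para:setup}, assume that $(\beta_n)_{n\in I}$ is bounded.
There are a periodic sequence of integers $(\pi_n)_{n\in\zz}$ and a set
$J\subseteq I$ such that:
\begin{enumerate}[\rm(i)]
\item $J=\{n\mid n\geq n_0\}$ for some $n_0$ if $I=\nn$, and $J=\zz$ if $I=\zz$;
\item $\beta_n\geq\pi_n$ for all $n\in J$;
\item $\beta_n=\pi_n$ on arbitrarily long intervals contained in $J$.
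\end{enumerate}
\end{lem}

\begin{proof}
Choose $D$ so that $x_n\in\cX_D$ is defined for all $n\in I$. By a \emph{tail}
we mean a subset $\{n\geq m\}$ of $I$ if $I=\nn$, and a subset $\{n\leq m\}$ if
$I=\zz$. As $\cX_D$ is Noetherian, there is a tail $T_0$ such that the closure
$\cY$ of $\{x_n\mid n\in T\}$ is the same for all tails $T\subseteq T_0$. Let
$\cY_1,\dots,\cY_r$ be the irreducible components of $\cY$.

Call $S\subseteq I$ \emph{generic for $a$} if $\{x_n\mid n\in S\cap T\}$ is a
dense subset of $\cY_a$ for every tail $T$. The set
\[ S_a=\{n\mid\text{$n,n-1\in T_0$ and $x_n\in\cY_a$}\} \]
is generic for $a$, because a dense subset of $\cY$ meets each component in a
dense subset. If a set that is generic for $a$ is a finite union of subsets,
then one of them is generic for $a$, since $\cY_a$ is irreducible and the tails
are nested.

Let $p^a_i$ be the least value of $b_i$ on $\cY_a$. For each $m$, the conditions
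$b_i(x)=p^a_i$ for $0\leq i\leq m$ define a nonempty open subset of $\cY_a$. By
\eqref{eq:shift}, if $S$ is generic for $a$, then:
\begin{enumerate}[(1)]
\item $\beta_{n+i}\geq p^a_i$ for all $n\in S$ and $i\geq0$;
\item for each $m$, some $n\in S$ satisfies $\beta_{n+i}=p^a_i$ for
$0\leq i\leq m$.
\end{enumerate}

For each $a$, choose an index $\sigma(a)$ such that
$\{n\in S_a\mid x_{n-1}\in\cY_{\sigma(a)}\}$ is generic for $a$. Given $i$,
property (2) provides an element $n$ of this set with
\[ p^a_i=\beta_{n+i}=b_{i+1}(x_{n-1})\geq p^{\sigma(a)}_{i+1}. \]
The self-map $\sigma$ of $\{1,\dots,r\}$ has a periodic point, say
$\sigma^q(a)=a$ with $q\geq1$. For this $a$ one has $p^a_i\geq p^a_{i+q}\geq0$
for all $i$. So there is an $i_0$ with $p^a_i=p^a_{i+q}$ for all $i\geq i_0$.

Choose a set $S$ that is generic for $a$ and lies in one residue class modulo
$q$. There is a sequence $\pi$ of period $q$ with $\pi_{n+i}=p^a_i$ for all
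$n\in S$ and $i\geq i_0$. Put $J=\{n+i\mid n\in S,\ i\geq i_0\}$. As $S$ meets
every tail, (i) holds, while (ii) and (iii) follow from (1) and (2).
\end{proof}

The estimate~\eqref{eq:uniform} leaves room for only finitely many strict
inequalities in (ii).

\begin{thm}\label{thm:bounded}
Let $L$ be a minimal complex of finite free $R$-modules that is either a
resolution of a module or exact. If the ranks of the modules $L_n$ are bounded,
then there is a periodic sequence $(\pi_n)_{n\in\zz}$ such that
$\rank_RL_n=\pi_n$ for all but finitely many $n\geq0$ in the first case, and for
all but finitely many $n\in\zz$ in the second.
\end{thm}

\begin{proof}
Use the notation of~\ref{para:setup}, and let $B$ be a bound for the $\beta_n$.
If $\beta_n=0$ for $n\gg0$, take $\pi=0$; in the exact case $L$ is then zero,
since finite projective dimensions are at most $\operatorname{depth}R$.
Otherwise~\eqref{eq:uniform} applies, and $d=1$ because $P_n(t)\leq B/(1-t)$. So
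$P_n(t)-\gamma/(1-t)$ is bounded independently of $n\in I$ and $t\in[t_0,1)$.

Take $\pi$ and $J$ from Lemma~\ref{lem:minorant}, and let $\mu$ be the mean of
$\pi$ over a period. The sums of $\pi_n-\mu$ over intervals are bounded. By
summation by parts, $\sum_{i\geq0}(\pi_{n+i}-\mu)t^i$ is bounded independently
of $n$ and of $t\in(0,1)$. For $n\in J$, set $\epsilon_n=\beta_n-\pi_n$; these
are nonnegative integers and they are bounded. We have shown that there is a
constant $C'$ with
\begin{equation}\label{eq:excess}
\Bigl|\sum_{i\geq0}\epsilon_{n+i}t^i-\frac{\gamma-\mu}{1-t}\Bigr|\leq C'
\qquad\text{for all $n\in J$ and $t_0\leq t<1$}.
\end{equation}

Fix $t$. Since $\epsilon$ is bounded and vanishes on arbitrarily long intervals,
the sum in~\eqref{eq:excess} can be made arbitrarily small by the choice of $n$.
Therefore $|\gamma-\mu|\leq C'(1-t)$. This holds for all $t\in[t_0,1)$, so
$\gamma=\mu$.

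Now fix $n$ and let $t\to1$ in~\eqref{eq:excess}. One obtains
$\sum_{i\geq0}\epsilon_{n+i}\leq C'$ for every $n\in J$. Hence at most $C'$ of
the integers $\epsilon_n$ are nonzero. As $I\smallsetminus J$ is finite, the
proof is complete.
\end{proof}

The modules of lower complete intersection dimension zero are the nonzero
totally reflexive modules of finite complexity. Such a module $N$ can have
bounded Betti numbers while those of $N^*=\Hom_R(N,R)$ grow
exponentially~\cite{JS}. When both sequences are bounded, they are mirror
images.

\begin{cor}
Let $N$ be a totally reflexive $R$-module such that $N$ and $N^*$ have bounded
Betti numbers. There is a periodic sequence $(\pi_n)_{n\in\zz}$ with
$\beta^R_n(N)=\pi_n$ and $\beta^R_n(N^*)=\pi_{-n-1}$ for $n\gg0$.
\end{cor}

\begin{proof}
One may assume that $N$ has no nonzero free summand. Splicing its minimal
resolution with the dual of that of $N^*$ then gives a minimal exact complex, to
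which Theorem~\ref{thm:bounded} applies.
\end{proof}

\section{Sublinear Growth}\label{sec:main}

It remains to show that a Betti sequence with a sublinear subsequence is
bounded. The following statement is equivalent to the theorem in the
introduction.

\begin{thm}\label{thm:main}
The following are equivalent for a homologically finite complex of $R$-modules
$X$.
\begin{enumerate}[\rm(a)]
\item The sequence $\beta^R_n(X)$ is eventually periodic.
\item The sequence $\beta^R_n(X)$ is bounded.
\item One has $\liminf_{n\to\infty}\beta^R_n(X)/n=0$.
\end{enumerate}
\end{thm}

\begin{proof}
After passing to a syzygy, assume that $X$ is a module. Clearly (a) implies (c),
and (b) implies (a) by Theorem~\ref{thm:bounded}.

``(c)$\implies$(b)''. Apply the notation of~\ref{para:setup} to the minimal
resolution of $X$, which we may assume is infinite. By Lemma~\ref{lem:ratio},
one has $\liminf s_n/n=0$.

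Step 1: $P_0$ converges on $(0,1)$. Write $F(0)=F=A\otimes_kV$. The DG module
$F^{\leq n+c}$ has the same homology as $F$ in degrees less than $n+c$, and in
the remaining degrees it lies in $A\otimes_k(V_n\oplus\dots\oplus V_{n+c})$. By
Lemma~\ref{lem:mult},
\[ \nu_A(t)\sum_{i\leq n+c}\beta_it^i\leq h_{F^{\leq n+c}}(t)
\leq h_F(t)+|A|s_nt^n. \]
Fix $t\in[t_0,1)$, so that $\nu_A(t)>0$. The series $h_F$ is a polynomial, and
$s_nt^n\to0$ along a subsequence. Hence $P_0(t)<\infty$.

Thus~\eqref{eq:uniform} holds. Evaluating $P_0$ at $1-1/n$ gives a constant
$C_1$ with
\begin{equation}\label{eq:partial}
\beta_0+\dots+\beta_{n-1}\leq C_1n^d\qquad\text{for all $n\geq1$}.
\end{equation}

Step 2: $d=1$. Suppose that $d\geq2$, and choose a real number $w>0$ so small
that $\exp(w)(\gamma-C_1w^d)>\gamma$. For large $n$, put $t=1-w/n$.
From~\eqref{eq:uniform} and~\eqref{eq:partial} one gets
\[ \gamma+C|A|w\,\frac{s_n}{n}\geq(1-t)^dP_n(t)
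\geq t^{-n}\bigl((1-t)^dP_0(t)-C_1w^d\bigr). \]
As $n\to\infty$, the right side tends to $\exp(w)(\gamma-C_1w^d)$. The left side
tends to $\gamma$ along a subsequence, a contradiction.

Step 3: the $\beta_n$ are bounded. By~\eqref{eq:partial} with $d=1$, there is an
integer $B$ for which $S=\{n\mid s_n\leq B\}$ is infinite. Take $D=|A|B$
in~\ref{para:space}, so that $x_n$ is defined for $n\in S$. The sets
\[ U_g=\{x\in\cX_D\mid
\text{$b_m(x)+\dots+b_{m+c}(x)\leq B$ for some $1\leq m\leq g$}\} \]
form an ascending chain of open subsets, so their union equals $U_g$ for some
$g$. Since $S$ is infinite, \eqref{eq:shift} shows that this union contains
$x_n$ for every $n\in S$. Consecutive elements of $S$ therefore differ by at
most $g$. So for $m\gg0$ one has $\beta_m=b_i(x_n)$ for some $n\in S$ and
$0\leq i<g$, and the functions $b_0,\dots,b_{g-1}$ are bounded on $\cX_D$.
\end{proof}

In complexity at most one, this removes the hypothesis of finite complete
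intersection dimension from~\cite[(3.10)(iv)]{SW}.

\begin{cor}
If $X$ is a homologically finite complex of $R$-modules with $\cx_R(X)\leq1$,
then $P^R_X(t)=f(t)/(1-t^q)$ for some $q\geq1$ and $f(t)\in\zz[t,t^{-1}]$. The
order of the pole at $t=1$ is $\cx_R(X)$.
\end{cor}

\begin{proof}
Let $q$ be an eventual period of the Betti sequence. Then
$f(t)=(1-t^q)P^R_X(t)$ is a Laurent polynomial. Its value at $1$ is the sum of
$q$ consecutive Betti numbers of large index, which is zero exactly when
$\cx_R(X)=0$.
\end{proof}

Duality gives the same alternative for injective resolutions.

\begin{cor}
The Bass numbers $\mu^n_R(X)=\dim_k\operatorname{Ext}^n_R(k,X)$ of a
homologically finite complex of $R$-modules $X$ either are eventually periodic
or satisfy $\mu^n_R(X)\geq\varepsilon n$ for some $\varepsilon>0$ and all
$n\gg0$.
\end{cor}

\begin{proof}
After completion, $R$ has a dualizing complex $D$. Up to a shift of indices, the
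Bass numbers of $X$ are the Betti numbers of the homologically finite complex
$\mathbf R\Hom_R(X,D)$; see~\cite[(18.2.32)]{CFH}. Apply Theorem~\ref{thm:main}.
\end{proof}

We close by showing that periodicity can fail over noncommutative
finite-dimensional algebras. The example combines a resolution of the kind
studied by Schulz~\cite{Schulz} with a linear recurrence of Lech~\cite{Lech}.

\begin{ex}\label{ex:nc}
Let $k=\mathbb F_p(\lambda)$ with $\lambda$ transcendental, set
$\kappa=1+\lambda$, and consider the $8$-dimensional algebra
\[ B=k\langle x,y,z\rangle/
(x^2,\ y^2,\ z^2,\ yx+\lambda xy,\ zx+\kappa xz,\ \lambda zy+\kappa yz). \]
The elements $u_n=x+\lambda^ny+\kappa^nz$ satisfy $u_nu_{n+1}=0$, and
$u_n,u_ny,u_nz,u_nyz$ are linearly independent. Left multiplication by
$u_1,u_2,\dots$ therefore gives a minimal free resolution of the right module
$M=B/u_1B$.

Let $N$ be the left $B$-module with basis $e,e'$, where $xe=ye=-ze=e'$ and
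$x,y,z$ annihilate $e'$. Then $u_ne=(1+\lambda^n-(1+\lambda)^n)e'$, which is
zero exactly when $n$ is a power of $p$. For $n\geq1$, the dimension of
$\Tor^B_n(M,N)$ is thus the number of powers of $p$ in $\{n,n+1\}$.

Right modules over
$\Lambda=\left(\begin{smallmatrix}B&N\\0&k\end{smallmatrix}\right)$ are pairs
$(M',W)$ equipped with a linear map $M'\otimes_BN\to W$. The indecomposable
projectives are $(B,N)$ and $(0,k)$. One resolves $(M,0)$ by inducing the
resolution of $M$ to $\Lambda$ and killing the homology $(0,\Tor^B_n(M,N))$ with
copies of $(0,k)$. The result is minimal, because $(0,N)$ lies in the radical of
$(B,N)$. In degree $n+1$ it has $1+\dim_k\Tor^B_n(M,N)$ indecomposable summands.
This sequence is bounded and is not eventually periodic.
\end{ex}

\end{document}
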